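\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\DD}{\mathbb D}
\newcommand{\HH}{\mathbb H}
\newcommand{\bB}{\mathbf B}
\newcommand{\cA}{\mathcal A}
\newcommand{\cS}{\mathcal S}
\newcommand{\eps}{\epsilon}
\newcommand{\ov}{\overline}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\area}{\operatorname{area}}
\newcommand{\head}[1]{\medskip\noindent{\bf #1}}

\begin{document}

\title[Neutral universality]{Hedgehogs and stable manifolds of neutral renormalization}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
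Suppose that an analytic map is close to a neutral quadratic polynomial on a neighborhood of its Mother Hedgehog, and has the same multiplier. We show that it carries a quasiconformal copy of the hedgehog, and that the renormalizations of the two maps approach each other exponentially fast. The allowed size of the perturbation and the rate are the same for all irrational rotation numbers.
\end{abstract}

\maketitle

\section{Introduction}

Numerical experiments of the 1980s \cite{MN,Wi,MP} suggested that the small-scale geometry of a Siegel disk with a critical point on its boundary is decided by the rotation number alone. The proposed explanation was that renormalization is hyperbolic, with stable manifolds given by fixing the multiplier. This amounts to two assertions about an analytic perturbation which is defined only near the disk and keeps the multiplier. First, the critical orbit should persist. Second, the renormalizations of the two maps should converge together at a geometric rate.

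For rotation numbers of bounded type, McMullen \cite{McM3} proved the second assertion for maps already known to be quasiconformally conjugate. Yampolsky \cite{Ya} obtained both assertions at fixed points of cylinder renormalization with rotation number $[N,N,\ldots]$, $N$ large. He relied on the work of Inou and Shishikura \cite{IS}, which gives hyperbolicity for rotation numbers of high type in a particular class of maps. The golden mean was treated with computer assistance by Gaidashev and Yampolsky \cite{GY}, and all periodic rotation numbers by Dudko, Lyubich and Selinger \cite{DLS}.

For a general irrational $\theta$, the polynomial
$$f_\theta(z)=e^{2\pi i\theta}z+z^2$$
may have no Siegel disk, or one which does not reach the critical point $c$. Dudko and Lyubich \cite{DL1,DL2} found the right substitute. Their {\it a priori} bounds produce the {\it Mother Hedgehog} $H_\theta$, a full continuum containing $0$ and $c$ which $f_\theta$ maps homeomorphically onto itself. Dudko, Lim and Lyubich \cite{DLL} then proved that the renormalization attractor of the family $f_\theta$ is rigid. Their theorem gives no rate of convergence and does not treat local perturbations; these questions belong to the hyperbolicity conjecture of \cite[Conjecture 3.5]{Du} and \cite{DLL}. In this paper we prove both assertions for $f_\theta$ with an arbitrary irrational $\theta$, with constants independent of $\theta$.

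Let $\Phi$ be the Riemann map from $\CC\setminus H_\theta$ to $\CC\setminus\ov\DD$. The Jordan domains
$$U_\theta(\eta)=H_\theta\cup\{\log|\Phi|<\eta\}$$
form a basis of neighborhoods of $H_\theta$. Denote by $\bB_\theta(\eta,\eps)$ the set of analytic maps $g:U_\theta(\eta)\to\CC$ with
$$g(0)=0,\qquad g'(0)=e^{2\pi i\theta},\qquad \|g-f_\theta\|:=\sup|g-f_\theta|<\eps .$$
Let $c_n=f_\theta^n(c)$, and let $p_n/q_n$ be the convergents of $\theta$. By the $n$-th renormalization we mean the pair of closest returns $(f^{q_n},f^{q_{n+1}})$ on the hedgehog, in the affine coordinate which sends $c_1$ to $0$ and $c_{1+q_n}$ to $1$.

\begin{thm}\label{main}
For every $\eta\in(0,1/3]$ there are positive constants $\eps,\alpha,C$ with the following property. For every irrational $\theta$ and every $g\in\bB_\theta(\eta,\eps)$ there is a quasiconformal homeomorphism $h:\CC\to\CC$, with Beltrami coefficient $\mu_h$, such that:
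\begin{itemize}
\item[(I)] $h(H_\theta)\subset U_\theta(\eta/2)$ and $h\circ f_\theta=g\circ h$ on $H_\theta$. Also, $h(0)=0$, and $h(c)$ is the only critical point of $g$ in $U_\theta(\eta/2)$.
\item[(II)] $\|\mu_h\|_\infty\le C\|g-f_\theta\|$, and on the postcritical set $h$ depends holomorphically on $g$.
\item[(III)] The essential supremum of $|\mu_h|$ over $U_\theta(s)$ tends to $0$ as $s\to0$.
\item[(IV)] The derivative $h'(c_1)$ exists and is not zero, and for $|z-c_1|\le1$
$$|h(z)-h(c_1)-h'(c_1)(z-c_1)|\le C|z-c_1|^{1+\alpha}.$$
\item[(V)] Put $r_n=c_{1+q_n}-c_1$. The $n$-th renormalizations of $f_\theta$ and $g$ are conjugated by
$$h_n(z)=\frac{h(c_1+r_nz)-h(c_1)}{h(c_1+r_n)-h(c_1)},$$
and $h_n(z)=z+O(|r_n|^\alpha)$ on bounded sets, uniformly in $\theta$ and $g$.
\end{itemize}
\end{thm}

\noindent
The scales $|r_n|$ decay at a uniform geometric rate by \cite{DL1}. Thus the stable set of $f_\theta$ contains a whole ball of definite size in the hyperplane of maps with the same multiplier, in the Siegel and Cremer cases alike.

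\begin{rem}
Theorem \ref{main} describes the stable manifolds through the quadratic polynomials. It is not the full conjecture of \cite{Du,DLL}, which also asks for an analytic operator that is hyperbolic on a neighborhood of the attractor. We do not construct such an operator.
\end{rem}

The proof has two halves. In \S\ref{s:stab} we extend $g$ to a quasiregular map of the plane and solve the linearized conjugacy equation by a Poincar\'e series. Liouville's theorem leaves a single obstruction, and the multiplier condition removes it. No {\it a priori} bounds are needed for this. In \S\ref{s:conv} we show that the Poincar\'e series of a quadratic differential loses a definite part of its mass by cancellation at each renormalization scale. This gives exponential convergence for quadratic-like perturbations, and complex interpolation extends it to all perturbations.

Several ideas are borrowed. Cancellation in Poincar\'e series and the inflexibility of deformations go back to McMullen \cite{McM1,McM2}. Infinitesimal rigidity through the push-forward of quadratic differentials is due to Thurston and Epstein \cite{Ep}; see also Levin \cite{Le}. The comparison of Poincar\'e series with escaping area is in the spirit of Avila and Lyubich \cite{AL}.

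\section{Preliminary considerations}

\noindent{\bf Some notations.}
We write $D_r(z)$ for a Euclidean disk and $D_r=D_r(0)$. For an open interval $J$ we put $\CC_J=(\CC\setminus\RR)\cup J$. The letters $C$ and $\kappa$ denote large and small positive constants, and $\gamma$ a constant in $(0,1)$. Their values may change, but they never depend on $\theta$. The symbol $\asymp$ and the words ``bounded'' and ``definite'' refer to such constants.

We abbreviate $f=f_\theta$ and $U(s)=U_\theta(s)$, and put $\beta_n=|q_n\theta-p_n|$, so that $\beta_n\ge\beta_{n+1}+\beta_{n+2}$. The filled Julia set of $f$ lies in $\ov D_2$, and $|f(z)|\ge12$ for $|z|\ge4$.

\head{Siegel disks and hedgehogs.}
We use the following two theorems.

\begin{thm}[\cite{Zh}]\label{zhang}
Let $\theta$ be of bounded type and $d\ge2$. There is $K=K(d,\theta)$ such that every Siegel disk with rotation number $\theta$ of a rational map of degree $d$ is a $K$-quasidisk with a critical point on its boundary.
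\end{thm}

\begin{thm}[\cite{DL1,DL2}]\label{hedge}
If $\theta$ is of bounded type, then $H_\theta$ is the closure of the Siegel disk $Z$ of $f_\theta$. For every irrational $\theta$ there are numbers $\theta_i\to\theta$ of bounded type such that $H_{\theta_i}\to H_\theta$ in the Hausdorff metric.
\end{thm}

Since $H_\theta\subset\ov D_2$ contains $0$ and $c$, and $|c|=1/2$, the maps $\Phi^{-1}$ form a precompact family. Hence for fixed $0<s<s'$ the domain $U(s')$ contains a definite neighborhood of $U(s)$. Also, $U(1/3)\subset D_3$.

\begin{lem}\label{faber}
Let $v$ be analytic in $U(\eta)$, with $|v|\le1$ and $v(0)=v'(0)=0$. Then $v=\sum_{k\ge0}v_k$, where the $v_k$ are polynomials with $v_k(0)=v_k'(0)=0$ and
$$|v_k|\le C(\eta)e^{-k\eta/3}\ \text{ on }U(\eta/2),\qquad |v_k|\le C(\eta)A^k\ \text{ on }D_{20}.$$
Here $A>1$ is an absolute constant.
\end{lem}

\begin{proof}
Expand $v=\sum a_kF_k$ in the Faber polynomials of $H_\theta$. Then $|a_k|\le e^{-k\eta}$. In $U(s)$, the polynomial $F_k$ is the Cauchy integral of $\Phi^k$ over $\partial U(s)$. Use this with $s=2\eta/3$, and with an absolute $s$ for which $U(s)\supset D_{21}$. Finally, subtract from each term its $1$-jet at $0$.
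\end{proof}

\head{The external map.}
The rest of this section is needed only in \S\ref{s:conv}. Let $\theta$ be of bounded type. We identify $\CC\setminus\ov Z$ conformally with $\HH/\ZZ$, and $\partial Z$ with the circle $\RR/\ZZ$. Lengths of arcs, and the notation $x+iy$, refer to this coordinate. Distances between points of $\CC\setminus\ov Z$ are hyperbolic.

Let $Z^*=2c-\ov Z$ be the {\it bubble}, so that $f^{-1}(\ov Z)=\ov Z\cup Z^*$. The map $f$ lifts to a conformal isomorphism from $\HH$, with the lifts of $Z^*$ removed, onto $\HH$. Therefore, if an open arc $J$ contains none of $c_1,\dots,c_t$, the inverse of $f^t$ on $J$ extends to a univalent map of $\CC_J$ which sends $\HH$ into itself. We call it the {\it branch along the circle}.

An {\it arc of level $n$} is the combinatorially shorter arc between $x$ and $f^{q_n}(x)$. We denote by $3I$ the union of such an arc $I$ and its two neighbors of the same level. Let $\ell_n(x)$ be the total length of the two arcs of level $n$ which end at $x$. Put
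$$\Gamma_n=\{x+i\ell_n(x)\},\qquad V_n=\ov Z\cup\{x+iy:\ y<\ell_n(x)\}.$$
The sets $V_n$ decrease with $n$. All levels considered below exceed a suitable absolute constant.

\begin{thm}[{\it A priori} bounds]\label{bounds}
The following hold with absolute constants.
\begin{itemize}
\item[(I)] \textup{\cite[Theorem 1.1]{DL1}} Adjacent arcs of the same level have comparable lengths.
\item[(II)] \textup{\cite[Theorem A(2b)]{DLim}} The bubble $Z^*$ lies in a cone $\{|x-c|\le Cy\}$.
\item[(III)] \textup{\cite{DL2}} There is $j$ such that $f(V_{n+j})\subset V_n$ for all $n$.
\end{itemize}
\end{thm}

We have restated these results in the external coordinate. In \cite{DL1}, part (I) is a bound on the extremal width of the exterior curves joining $I$ to the complement of $3I$. This is equivalent, because that complement contains $f^{-1}(I)$, whose length is at least $|I|/2$.

Part (III) is the form in which we use the Sector Bounds Theorem of \cite{DL2}; see also \cite[Theorem 1.5]{DL1} and \cite[\S2]{Lim}. That theorem asserts that the sector renormalizations are precompact. In particular, they are defined, as first return maps, on definite neighborhoods of their critical points. In the plane of $f$, this says that the exterior half-disk of radius $\kappa\ell_n(c)$ at $c$ is mapped to the union of $\ov Z$ and the sector of level $n$, which lies in $V_{n-O(1)}$. Away from the cone around $Z^*$, the inclusion in (III) follows from (I) and Koebe's theorem.

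From (I) and the inequality $\beta_n\ge2\beta_{n+2}$ we get
\begin{equation}\label{real}
\ell_{n+2}\le\gamma\,\ell_n,\qquad\text{and}\qquad\ell_n(x')\asymp\ell_n(x)\ \text{ if }\ |x'-x|\le\kappa\ell_n(x).
\end{equation}
These have two consequences, the second by Koebe's theorem.
\begin{itemize}
\item[(N)] For every $R$ there is $j$ such that the $R$-neighborhood of $V_{n+j}\setminus\ov Z$ lies in $V_n$.
\item[(K)] Let $I\ni x$ be an arc of level $n$ such that the interior of $3I$ contains none of $c_1,\dots,c_t$. On the ball of radius $R$ about $x+i\ell_n(x)$, the branch of $f^{-t}$ along the circle has hyperbolic derivative at least $1/C(R)$. The image of this ball lies within distance $C(R)$ of the point of $\Gamma_n$ above $f^{-t}(x)$.
\end{itemize}

By symmetry, $Z^*$ has harmonic measure $1/2$ in the complement of $\ov Z\cup Z^*$, seen from infinity. So it reaches a definite height. Being connected, it passes by (II) within a bounded distance of $c+iy$ for every small $y$. Part (II) also gives:
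\begin{itemize}
\item[(B)] If Brownian motion started at $x+iy$ hits $Z^*$ before $\ov Z$ with probability at least $\kappa$, then $|x-c|\le C(\kappa)y$.
\end{itemize}

\section{Proof of the main theorem: stability}\label{s:stab}

In this section $\theta$ is of bounded type, $\eps$ is small, and constants depend only on $\eta$. A map $g\in\bB_\theta(\eta,\eps)$ has a single critical point $c(g)$ in $U(4\eta/5)$, and this point is close to $c$. Until Proposition \ref{stab} we make the following assumption.
\begin{itemize}
\item[$(*)$] The Siegel disk $Z_g$ of $g$ is a Jordan domain, $\ov Z_g\subset U(\eta/5)$, and $c(g)\in\partial Z_g$.
\end{itemize}

\head{A Poincar\'e series for the perturbed map.}
Choose a smooth function $\chi$ with bounded $C^2$ norm, equal to $1$ on $U(3\eta/5)$ and supported in $U(4\eta/5)$. Put
$$G=f+\chi\cdot(g-f),\qquad \cA=\ov{U(4\eta/5)}\setminus U(3\eta/5).$$
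Then $\|G-f\|_{C^2}\le C\eps$. The map $G$ is a smooth double cover of the plane branched at $c(g)$, and it is analytic outside $\cA$. Let $\rho$ be the hyperbolic metric of $\Omega=D_{10}\setminus\ov Z_g$. We have $G^{-1}(\Omega)\subset\Omega$, and $G:G^{-1}(\Omega)\to\Omega$ is a covering.

\begin{lem}\label{expand}
The map $G$ does not decrease the $\rho$-length of any tangent vector to $G^{-1}(\Omega)$. Outside $U(\eta/4)$ it expands lengths by a factor of at least $1+\kappa$.
\end{lem}

\begin{proof}
Suppose the second claim fails at points $z_i$ for a sequence of maps with $\eps_i\to0$. We may assume that $G_i$ converges in $C^1$ to a quadratic polynomial $f$, that $\ov Z_{g_i}$ converges to a continuum $P$, and that $z_i\to z$. Then $f(P)\subset P$, the critical point of $f$ belongs to $P$, and $z$ lies in the outer component $W$ of $D_{10}\setminus P$.

If $f(z)\in P\cup\partial D_{10}$, then the density at $G_i(z_i)$, and with it the expansion, tends to infinity. Otherwise the hyperbolic densities converge, and the expansion tends to $\rho_{W'}(z)/\rho_W(z)$. Here $W'$ is the component of $f^{-1}(D_{10}\setminus P)$ containing $z$. Since $W'\subset W\cap D_4$, this ratio exceeds $1$, a contradiction.

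It remains to treat $O=G^{-1}(\Omega)\cap U(\eta/2)$, where $G$ is analytic. Let $\rho'\le\rho$ be the hyperbolic metric of the complement in $D_{10}$ of a closed subdisk of $Z_g$. The function $u=\log(G^*\rho/\rho')$ satisfies $\Delta u=\rho'^2(e^{2u}-1)$ in $O$, so it has no negative minimum. It is positive on $\partial U(\eta/2)$ and tends to $+\infty$ at the rest of $\partial O$. Thus $u\ge0$. Now let the subdisk exhaust $Z_g$.
\end{proof}

\begin{lem}\label{poincare}
For every function $\nu$ supported in $\cA$,
$$\Big\|\sum_{t\ge0}|\nu|\circ G^t\Big\|_{L^4(\CC)}\le C\|\nu\|_{L^4(\CC)}.$$
\end{lem}

\begin{proof}
Choose a function $0\le b\le1$ with bounded gradient, equal to $1$ on $\cA$ and supported in $D_4\setminus U(\eta/2)$. Put $b_t=\sum_{i<t}b\circ G^i$ and $Q=\ov D_5\setminus U(2\eta/5)$. For $0<s\le1$ and $N\ge1$ define
$$\Theta(w)=\sum_{t=0}^N\ \sum_{G^t(z)=w}\frac{e^{sb_t(z)}}{\operatorname{Jac}G^t(z)},\qquad w\in Q.$$
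We first show that
\begin{equation}\label{harnack}
\sup\nolimits_Q\Theta\le C\inf\nolimits_Q\Theta .
\end{equation}
Near $Q$ we have $\rho\asymp1$. Fix a definite $r>0$ such that the $\rho$-balls of radius $r$ centered in $Q$ are disks, and every set of $\rho$-diameter at most $2r$ which meets $\supp b$ lies in $Q$. Let $w_0\in Q$, and let $w_0'$ be within distance $r/2$ of it. Lifting the geodesic between them pairs each backward orbit $(w_t)$ with a backward orbit $(w_t')$.

Put $t_0=0$. Let $t_{k+1}$ be the first time after $t_k$ at which the pull-back of the $r$-ball about $w_{t_k}$ meets $\supp b$. By Lemma \ref{expand} this pull-back lies in $Q$, so the step which produced it is a definite contraction. Hence the distance between $w_{t_k}$ and $w'_{t_k}$ is at most $(1+\kappa)^{-k}r/2$.

Strictly between the times $t_k$ and $t_{k+1}$, the inverse branch is conformal on that $r$-ball, and $b$ vanishes on its image. By Koebe's theorem, the logarithms of its Jacobians at the two points differ by $O((1+\kappa)^{-k})$. The same bound holds for the step at time $t_{k+1}$, because $b$ and $\log\operatorname{Jac}G$ are Lipschitz near $Q$. Summing over $k$, we see that corresponding terms of $\Theta(w_0)$ and $\Theta(w_0')$ are comparable. A chain of boundedly many balls now gives (\ref{harnack}).

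An orbit visits the annulus $E=\{4\le|z|\le5\}\subset Q$ at most once. Since $e^{sb}-1\le2sb$, it follows that
$$\int_E\Theta\le\int_{D_5}e^{sb_N}\le25\pi+2s\int_{D_5}\sum_{t<N}e^{sb_t}\,b\circ G^t\le25\pi+2s\int b\,\Theta .$$
By (\ref{harnack}), $\sup_Q\Theta\le C+Cs\sup_Q\Theta$. Fix a definite $s$ with $Cs\le1/2$. Then $\Theta\le C$ on $Q$, independently of $N$.

At the $k$-th visit of an orbit to $\cA$ we have $b_t\ge k-1$. H\"older's inequality therefore gives
$$\Big(\sum_t|\nu|\circ G^t\Big)^4\le\Big(\sum_{k\ge0}e^{-sk/3}\Big)^3\sum_te^{sb_t}\,|\nu|^4\circ G^t .$$
The integral of the last sum is $\lim_N\int|\nu|^4\Theta\le C\|\nu\|_4^4$.
\end{proof}

\head{The linearized equation.}

\begin{prop}\label{linear}
Let $v$ be analytic in $U(\eta)$, with $|v|\le1$ and $v(0)=v'(0)=0$. Let $c_n(\xi)$ be the critical orbit of $g+\xi v$. Then $|c_n'(0)|\le C$ for all $n\ge1$.
\end{prop}

\begin{proof}
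For $\mu\in L^4$ supported in $\ov D_4$, let $X$ be its Cauchy transform. Thus $\bar\partial X=\mu$, $X=O(1/z)$ at infinity, and $\|X\|_\infty+\|\partial X\|_4\le C\|\mu\|_4$. We look for $\mu$ such that the continuous function
$$E=X\circ G-\partial G\cdot X-\chi v$$
is analytic. By the chain rule, the equation $\bar\partial E=0$ reads
$$\mu-T\mu=\nu(\mu),\qquad T\mu=\frac{\ov{\partial G}}{\partial G}\,\mu\circ G,\qquad
\nu(\mu)=\frac{(\partial X\circ G)\,\bar\partial G-X\,\bar\partial\partial G-v\,\bar\partial\chi}{\partial G}.$$
The function $\nu(\mu)$ is supported in $\cA$. It is an affine function of $\mu$, whose linear part has norm $O(\eps)$ in $L^4$ and whose constant term is bounded. Moreover, $|T\mu|=|\mu|\circ G$. By Lemma \ref{poincare}, the map $\mu\mapsto\sum_{t\ge0}T^t\nu(\mu)$ is a contraction for small $\eps$. Its fixed point solves the equation and has bounded norm. It vanishes on $Z_g$, since orbits in $Z_g$ avoid $\cA$.

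The function $E$ is analytic away from $c(g)$, hence entire, and it is bounded at infinity. So it is a constant $-a$, and near $\ov Z_g$ we have
$$X\circ g-g'X=v-a .$$
Now $X$ is analytic near $0$. Differentiating at $0$ gives $-g''(0)X(0)=v'(0)=0$, so $X(0)=0$. Evaluating at $0$ then gives $a=0$.

It follows that $X(c_1(0))=v(c(g))=c_1'(0)$. The sequences $X(c_n(0))$ and $c_n'(0)$ both satisfy the recursion $x_{n+1}=g'(c_n(0))x_n+v(c_n(0))$. They therefore coincide, and $|c_n'(0)|\le\|X\|_\infty\le C$.
\end{proof}

\head{Persistence of the Siegel disk.}
We now drop assumption $(*)$.

\begin{prop}\label{stab}
There is $\eps_0=\eps_0(\eta)$ with the following property. For every $\theta$ of bounded type and every $g\in\bB_\theta(\eta,\eps_0)$, there is a quasiconformal homeomorphism $h$ of the plane, conformal in $Z$, such that $h(\ov Z)\subset U(\eta/4)$, $h(0)=0$, $h(c)=c(g)$, and $h\circ f=g\circ h$ on $\ov Z$.
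\end{prop}

\begin{proof}
First let $v$ be a polynomial with $v(0)=v'(0)=0$ and $|v|\le1$ on $U(\eta)$. Put $g_\xi=f+\xi v$ for $|\xi|<\eps$, and let $Z_\xi$ be its Siegel disk at $0$.

The set $\ov Z_\xi$ depends continuously on $\xi$. To see this, let $\xi_i\to\xi$. The conformal radii of $Z_{\xi_i}$ are bounded below by Siegel's theorem, and bounded above because $c(g_{\xi_i})\notin Z_{\xi_i}$. By Theorem \ref{zhang}, the linearizing maps $\DD\to Z_{\xi_i}$ extend to the sphere with uniformly bounded dilatation. (This bound depends on $\theta$ and $v$, which is harmless here.) Any limit $\varphi$ conjugates the rotation of $\ov\DD$ to $g_\xi$. The set $\varphi(\ov\DD)$ avoids the fixed point $\infty$, and its boundary contains a limit of critical points. Hence $\varphi(\ov\DD)=\ov Z_\xi$.

Suppose $\ov Z_\xi\subset U(\eta/5)$ for all $\xi$ in a segment $[0,\xi_0)$. The critical point on $\partial Z_\xi$ must then be $c(g_\xi)$, so $(*)$ holds, and the critical orbit is dense in $\partial Z_\xi$. By Proposition \ref{linear}, every point of this orbit is within $C\eps$ of $\ov Z$. For small $\eps$ this gives $\ov Z_\xi\subset U(\eta/10)$. By continuity, we conclude that $(*)$ holds for all $|\xi|<\eps$.

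Normalize the linearizing map $\varphi_\xi:\ov\DD\to\ov Z_\xi$ by $\varphi_\xi(1)=c(g_\xi)$. Its values at the points $e^{2\pi in\theta}$ are the points of the critical orbit, so they are bounded holomorphic functions of $\xi$. By density and Cauchy's formula, the same holds at every point of $\ov\DD$. Thus $\varphi_\xi\circ\varphi_0^{-1}$ is a holomorphic motion of $\ov Z$. By \cite{Sl} it extends to the plane, and the extension is $3$-quasiconformal for $|\xi|\le\eps/2$.

For a general $g$, apply this with $\eta/2$ in place of $\eta$ to the partial sums of the series from Lemma \ref{faber}, and pass to a limit.
\end{proof}

\section{Proof of the main theorem: convergence of renormalizations}\label{s:conv}

Until the last step of the proof, $\theta$ remains of bounded type.

\head{Geometry near the critical point.}
Put $z_n=c+i\ell_n(c)$ and $w_n=c_1+i\ell_n(c_1)$.

\begin{lem}\label{geom}
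The following hold with absolute constants.
\begin{itemize}
\item[(I)] $\ell_{n+1}(c)\asymp\ell_n(c)$ and $\ell_{n+1}(c_1)\asymp\ell_n(c_1)$.
\item[(II)] Both inverse branches of $f$ send $w_n$ to within a bounded distance of $z_n$, with hyperbolic derivative bounded below.
\item[(III)] Let $T=q_{n-3}$. There are topological disks $\Delta_0,\dots,\Delta_T$ with bounded overlap such that $f:\Delta_t\to\Delta_{t+1}$ is conformal. Each of them contains a definite ball and lies within a bounded distance of a point of $\Gamma_n$. For $\Delta_0$ this point is $w_n$. If $n-l\ge3$ is odd, then $\Delta_{q_l}$ lies within distance $C(n-l)$ of $w_n$, where the constant depends only on $n-l$.
\end{itemize}
\end{lem}

\begin{proof}
(I) Say that $c_{q_n}$ is to the right of $c$, and let $m$ be the midpoint of the arc between them. Put $J=(c_{q_{n+1}},c_{q_n})\ni c$. The branch $u$ of $f^{-q_{n+1}}$ along the circle maps $J$ onto $J'=(c,c_{q_n-q_{n+1}})$ and moves points to the right. If $u(c)\ge m$, then $\ell_{n+1}(c)\asymp\ell_n(c)$ by Theorem \ref{bounds}(I). Suppose $u(c)<m$.

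The image of $u:\CC_J\to\CC_{J'}$ omits the bubble. In the hyperbolic metric of $\CC_{J'}$, every point of $(c,m]$ is within a bounded distance of the bubble. So $u$ is a definite contraction on the preimage of this interval, and
$$d_{\CC_{J'}}(u(c),m)\le\gamma\,d_{\CC_J}(c,u^{-1}(m))\le\gamma\,d_{\CC_J}(c,m).$$
The first and the last distance are both $\frac12\log(\ell_n(c)/\ell_{n+1}(c))+O(1)$. Hence this ratio is bounded.

For real $x$ near $c$, Theorem \ref{bounds}(II) shows that $f$ extends by reflection to a univalent map of $D_{\kappa|x-c|}(x)$ which omits $c_1$. Thus $|x-c|\,|f'(x)|\le C|f(x)-c_1|$. Integrating from $c_{q_{n+2}}$ to $c_{q_n}$ gives $\ell_{n+2}(c_1)\asymp\ell_n(c_1)$.

(II) Apply (K) to the second arc of level $n$ to the left of $c_1$, and to the second one to the right. The two resulting branches are different, because a path over $c_1$ from one arc to the other, closed up through $Z$, winds once around $c_1$.

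(III) The critical points of $f^T$ on the circle are at combinatorial distance at least $\beta_{n-3}>2\beta_n$ from $c_1$. So we may take for $\Delta_T$ a definite ball about the point of $\Gamma_n$ above $c_{1+T}$, and pull it back along the circle using (K). Then $\Delta_t$ lies near the point of $\Gamma_n$ above $c_{1+t}$. The arcs of level $n$ which start at the points $c_{1+t}$ are disjoint, so the overlap is bounded.

By (I), it remains to check that $\ell_n(c_{1+q_l})\asymp\ell_n(c_1)$ when $n-l\ge3$ is odd. The arc $I=[c_{1+q_{l+2}},c_{1+q_l}]$ contains an arc of level $n$ which ends at $c_{1+q_l}$. There are no critical values of $f^{q_l}$ in $(c_1,c_{1+2q_l})$. By (I), the arc $I$ and both components of its complement in this interval have length $\asymp\ell_l(c_1)$. So does $f^{-q_l}(I)$, which ends at $c_1$ and has combinatorial length between $\beta_{l+1}$ and $\beta_l$. By Koebe's theorem, $|(f^{-q_l})'|\asymp1$ on $I$, and the claim follows.
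\end{proof}

The next lemma says that an escaping orbit cannot skip a scale.

\begin{lem}\label{barrier}
There are $j_0$ and $R_0$ such that every orbit in $\CC\setminus\ov Z$ which starts in $V_{l+j_0}$ and leaves $V_l$ first comes within distance $R_0$ of $z_l$.
\end{lem}

\begin{proof}
Let $\cS=\{|x-c|\le C_0y\}$, where $C_0$ is a large constant. By Theorem \ref{bounds}(III), property (N) and Lemma \ref{geom}(I), we have:
\begin{itemize}
\item[(S)] If $z\in\cS\cap V_l$ and $f(z)\notin V_{l+j}$, then $z$ is within distance $C(j)$ of $z_l$.
\end{itemize}
Let $z=x+iy$ be the last point of the orbit before it first leaves $V_l$. If $z\in\cS$, we are done by (S). Otherwise $f$ has bounded distortion on $D_{\kappa C_0y}(x)$. If $\ell_l(x)/y$ exceeded a large absolute constant, this and (\ref{real}) would give $f(z)\in V_l$. So $z$ is within a bounded distance of the point of $\Gamma_l$ above $x$, and the bound does not depend on $C_0$.

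Take an arc $I\ni x$ of level $l$. Pull it back along the circle until the first time $t\ge0$ at which the interior of $3f^{-t}(I)$ contains $c_1$. By (K), the corresponding pull-backs of $z$ stay within a bounded distance of $\Gamma_l$. For large $j_0$ they lie outside $V_{l+j_0}$, so none of them is the initial point of the orbit.

If the orbit, traced backwards, follows these pull-backs up to time $t$, then it arrives near $w_l$. The preceding point is then near $z_l$, by Lemma \ref{geom}(II). Otherwise, at some step the orbit takes the other inverse branch of $f$. That branch sends the current arc to the boundary of $Z^*$, and the arc has definite harmonic measure seen from the current point. By (B), the preimage lies in $\cS$ if $C_0$ is large. Now apply (S).
\end{proof}

\head{Cancellation in the Poincar\'e series.}
Let $\omega$ be a $2$-quasiconformal homeomorphism of the plane such that $g=\omega\circ f\circ\omega^{-1}$ is analytic on $\omega(D_4)$. Put
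$$\Omega=\omega(D_{10}\setminus\ov Z),\qquad F=\omega\big(D_{10}\setminus f^{-1}(D_{10})\big).$$
We keep the names $V_n,Z^*,w_n,\Delta_t$ for the images under $\omega$, and now measure distances in the hyperbolic metric $\rho$ of $\Omega$. The injectivity radius of $\Omega$ is bounded below.

On $D_4$, the hyperbolic metrics of $\CC\setminus\ov Z$ and $D_{10}\setminus\ov Z$ are comparable. Also, $\omega$ and its inverse have a uniform modulus of continuity for the hyperbolic metrics. So the statements above about distances and definite balls remain valid, with other constants. Choose $y_k\in Z^*$ within a bounded distance of $\omega(z_k)$, and let $B_k(R)$ be the ball of radius $R$ about $y_k$. By (\ref{real}), for each $R$ these balls have bounded overlap, and they are disks when $k$ is large. We enlarge $R_0$ so that the orbits in Lemma \ref{barrier} meet $B_l(R_0)$.

For a holomorphic quadratic differential $\psi$ on $\Omega$, the push-forward $g_*\psi$ is the sum of $u^*\psi$ over the two inverse branches $u$ of $g$. It is holomorphic on $\Omega$, and $\int|g_*\psi|\le\int|\psi|$.

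\begin{prop}\label{key}
For every $\gamma<1$ there are $C$ and $\gamma_1<1$ with the following property. Suppose that $\int_\Omega|\psi|\le1$ and that, for some $n$,
$$e_k:=\int_{\Omega\setminus V_k}|\psi|\le\gamma^{n-k}\quad\text{for all }k.$$
Then for every $0<s<1$ the differential $\phi=\sum_{t\ge0}s^tg_*^t\psi$ satisfies $\int_F|\phi|\le C\gamma_1^n$.
\end{prop}

The proof takes three lemmas. The differential $\phi$ is holomorphic and integrable, and $\phi=\psi+sg_*\phi$. Put $M_k(R)=\sup_{B_k(R)}|\phi|/\rho^2$. Define a measure $\delta$ on $\Omega$ by
\begin{equation}\label{defect}
\delta(E)=\int_E|\psi|+\int_{g^{-1}(E)}|\phi|-\int_E|\phi| .
\end{equation}
If $\phi_1$ and $\phi_2$ are the two local terms of $g_*\phi$, then
\begin{equation}\label{cancel}
\delta\ge|\phi_1|+|\phi_2|-|\phi_1+\phi_2|\ge0 .
\end{equation}
So $\delta$ accounts for all the mass lost to cancellation. Clearly $\delta(\Omega)\le1$.

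\begin{lem}\label{flux}
There is $j_1$ such that, for all large $l$,
$$\delta(\Omega\setminus V_{l-j_1})+\int_F|\phi|\le e_{l+j_0}+CM_l(R_0).$$
\end{lem}

\begin{proof}
Choose $j_1\ge0$ with $B_l(R_0)\subset V_{l-j_1}$. Let $O$ be the set of points whose orbits reach $\Omega\setminus V_{l-j_1}$ without meeting $B_l(R_0)$. By Lemma \ref{barrier}, $O$ is disjoint from $V_{l+j_0}$. Moreover, $g^{-1}(O)\setminus O\subset B_l(R_0)$ and $F\subset O\setminus g^{-1}(O)$. Now apply (\ref{defect}) to $O$.
\end{proof}

The next lemma provides, on average over the scales, the doubling property needed for a normal family argument.

\begin{lem}\label{doubling}
For every $R\ge R_0+1$ there is $C(R)$ such that, if $k_0$ and $j$ are large enough in terms of $R$, then for all $m\ge k_0$
$$\sum_{k=k_0}^mM_k(R)\le C(R)\Big(\sum_{k=k_0}^mM_k(1)+E_m\Big).$$
Here one may take either $E_m=1$ or $E_m=e_{m+2j}+M_{m+j}(R)$.
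\end{lem}

\begin{proof}
Constants in this proof depend on $R$. Inverse branches of $g^t$, $t\ge1$, contract $\rho$ and omit $Z^*$. So the image of $B_{k'}(R)$ under such a branch has diameter at most $2R$ in the hyperbolic metric of $\Omega\setminus Z^*$. Since $Z^*$ contains a continuum of definite size through $y_k$, there is a definite $r>0$ such that
\begin{equation}\label{small}
\text{every such image which meets $B_k(r)$ is contained in $B_k(1)$.}
\end{equation}

For $k_0\le k\le m$, consider the tree of inverse branches $u$ of the iterates $g^t$ on $B_k(R)$. {\it Stop} a branch at the first $t\ge1$ for which $u(B_k(R))$ lies in some $B_{k'}(1)$ with $k_0\le k'\le m$. To obtain the second choice of $E_m$, also stop it if $u(B_k(R))$ meets $B_{m+j}(R_0)$. Regrouping the series, we have on $B_k(R)$
\begin{equation}\label{tree}
\phi=\sum_{u\text{ just stopped}}s^t\,u^*\phi+\sum_{u\text{ not yet stopped}}s^t\,u^*\psi .
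\end{equation}

The sets $u(B_k(r))$, taken over all $k$ and all branches in (\ref{tree}) with $t\ge1$, have bounded overlap. Indeed, suppose a point belongs to two of them, with data $(k,u,t)$ and $(k',u',t')$, where $t<t'$. At time $t'-t$, the pull-back of $B_{k'}(R)$ along $u'$ meets $B_k(r)$. By (\ref{small}), $u'$ would have been stopped then. So $t=t'$, and this leaves boundedly many choices.

By Koebe's theorem, the square of the hyperbolic derivative of $u$ on $B_k(R)$ is at most $C\area u(B_k(r))$, with area measured in the metric $\rho$. Therefore the branches stopped in $B_{k'}(1)$ contribute at most $CM_{k'}(1)$ to $\sum_kM_k(R)$.

For the second sum in (\ref{tree}), let $\Psi(z)$ be the supremum of $|\psi|/\rho^2$ over the ball of radius $2R$ about $z$. A branch $u$ contributes at most $C\int_{u(B_k(r))}\Psi\rho^2$. By the mean value inequality and bounded overlap, the total is at most $C$ times the mass of $\psi$ on the $(2R+1)$-neighborhood of the union of the images. This proves the lemma with $E_m=1$.

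Now use the second stopping rule as well. By Lemma \ref{barrier}, the image of a branch which has not been stopped is disjoint from $V_{m+j+j_0}$. So by (N) the second sum contributes at most $Ce_{m+2j}$.

Finally, suppose $u(B_k(R))$ meets $B_{m+j}(R_0)$. By Lemma \ref{barrier}, the earlier pull-backs met $B_l(R_0)$ for all but boundedly many $l$ between $m$ and $m+j$. Each such pull-back lies within distance $R_0+2R$ of $Z^*$, so the step which produced it is a definite contraction. For large $j$, the image of $u$ thus has diameter less than $1$ and lies in $B_{m+j}(R)$. These branches contribute at most $CM_{m+j}(R)$.
\end{proof}

\begin{lem}\label{loss}
There is $R_1\ge R_0+1$ with the following property. For every $A_1$ there are $R_2\ge R_1$ and $j_2$, and then for every $A_2$ there is $\kappa>0$, such that the inequalities
$$M_k(R_1)\le A_1M_k(1),\qquad M_k(R_2)\le A_2M_k(1),$$
for $k$ large enough in terms of $A_1$, imply that $\delta(V_{k-j_2}\setminus V_{k+j_2})\ge\kappa M_k(1)$.
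\end{lem}

\begin{proof}
Take the disks $\Delta_t$ of Lemma \ref{geom}(III) at level $k$. Choose $R_1$ so that $B_k(R_1-1)$ contains both preimages of $\Delta_0$ and both preimages of $\Delta_T$. Normalize $\phi$ so that $M_k(1)=1$. By Lemma \ref{geom}(II), each preimage of $\Delta_0$ contains a definite ball. By normality, there is $A=A(A_1)$ such that each of the four preimages has $|\phi|$-mass at most $A$, and those of $\Delta_0$ have mass at least $1/A$.

Choose $N$ with $(1+A^{-2})^N>2A^2$. Let $W$ be a ball about $w_k$, of radius depending only on $N$, which contains $\Delta_0$ and the $N$ disks $\Delta_{q_l}$ with $l=k-5,k-7,\dots,k-3-2N$. Choose $R_2$ so that $B_k(R_2)$ contains both preimages of the $1$-neighborhood of $W$. Choose $j_2$ so that $W$ and all the $\Delta_t$ lie in $V_{k-j_2}\setminus V_{k+j_2}$.

Suppose that the $\delta$-measure of this set tends to $0$ along a sequence of examples. Identify $W$ with a fixed disk. The two terms $\phi_1,\phi_2$ of $g_*\phi$ are uniformly bounded near $\ov W$, so we may assume that they converge. By (\ref{cancel}), the limits satisfy $|\phi_1+\phi_2|=|\phi_1|+|\phi_2|$. They are holomorphic, so their ratio is a positive constant. Comparing masses on $\Delta_0$ shows that this constant lies in $[A^{-2},A^2]$.

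Let $\Delta_{-1}$ be one of the preimages of $\Delta_0$. Let $m_t$ be the $|\phi|$-mass of $\Delta_t$, and $m_{t-1}^*$ the mass of the preimage of $\Delta_t$ other than $\Delta_{t-1}$. By (\ref{defect}),
$$m_t\ge m_{t-1}+m^*_{t-1}-\delta(\Delta_t),\qquad 0\le t\le T.$$
The overlap is bounded, so $\sum_t\delta(\Delta_t)\to0$. At each of the $N$ times $t=q_l<T$ we have $\Delta_t\subset W$, and hence $m^*_{t-1}\ge A^{-2}m_{t-1}-o(1)$. It follows that
$$A\ge m_{T-1}\ge(1+A^{-2})^Nm_{-1}-o(1)\ge2A-o(1),$$
which is absurd.
\end{proof}

\begin{proof}[Proof of Proposition \ref{key}]
In the notation of Lemma \ref{doubling}, put $A_1=8C(R_1)$. Take the corresponding $R_2$ and $j_2$, and put $A_2=8C(R_2)$. Fix $k_0$ and $j$ large enough for all three lemmas, with $j\ge j_0+j_1+j_2$. Let $E_m$ be either $1$ or $e_{m+2j}+M_{m+j}(R_2)$. We claim that
\begin{equation}\label{sum}
S_m:=\sum_{k=k_0}^mM_k(R_2)\le CE_m .
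\end{equation}

By Lemma \ref{doubling}, it suffices to bound $\Sigma=\sum_{k=k_0}^mM_k(1)$ by $CE_m$. We may assume that $\Sigma>E_m$. Then $\sum_kM_k(R_i)\le2C(R_i)\Sigma$ for $i=1,2$. So the levels $k$ which violate one of the two hypotheses of Lemma \ref{loss} carry at most half of $\Sigma$. Summing that lemma over the remaining levels gives
$$\kappa\Sigma/2\le2j_2\,\delta(\Omega\setminus V_{m+j_2}).$$
The right side is at most $CE_m$. For the first choice of $E_m$ this holds because $\delta(\Omega)\le1$, and for the second by Lemma \ref{flux} with $l=m+j$. This proves (\ref{sum}).

The first choice shows that $S_m\le C$ for all $m$. The second gives $S_m\le C(S_{m+j}-S_m+e_{m+2j})$, and so
$$S_m\le\frac C{C+1}\,S_{m+j}+\gamma^{n-m-2j}.$$
Iterating about $n/(2j)$ times from $m=k_0$, we obtain $S_{k_0}\le C\gamma_1^n$. Lemma \ref{flux} with $l=k_0$ finishes the proof.
\end{proof}

\head{Decay of the dilatation.}

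\begin{prop}\label{decay}
There are $\eps,C$ and $\gamma<1$, depending only on $\eta$, with the following property. For $\theta$ of bounded type and $g\in\bB_\theta(\eta,\eps)$, the map $h$ of Proposition \ref{stab} can be chosen so that
$$\|\mu_h\|_\infty\le C\|g-f\|,\qquad|\mu_h|\le C\gamma^n\ \text{ on }V_n\ \text{ for all }n .$$
\end{prop}

\begin{proof}
Transport the Beltrami coefficient of $h$ by $\Phi$ to the exterior of $\DD$, and extend it by zero to $\DD$. Let $S$ be the Schwarzian derivative, in $\DD$, of the solution of the Beltrami equation. For $z\notin\ov Z$ put
$$N_g(z)=(1-|\zeta|^2)^2S(\zeta),\qquad\zeta=1/\ov{\Phi(z)} .$$
This is the Bers embedding of the Teichm\"uller class of $h$ on the exterior of $Z$. It depends only on $h|\partial Z$, hence only on $g$.

By Proposition \ref{stab}, the critical orbit moves holomorphically over the ball $\bB_\theta(\eta/2,\eps_0(\eta/2))$, and therefore so does $\partial Z$. Thus $N_g(z)$ is holomorphic along holomorphic curves in this ball \cite{BR}. It is bounded by $6$, and the Schwarz lemma gives $|N_g|\le C\|g-f\|$.

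For small $\eps$, the theorem of Ahlfors and Weill \cite{AW} lets us redefine $h$ outside $\ov Z$, as a map of the sphere, so that $|\mu_h|=|N_g|/2$ there. A correction near infinity with dilatation $O(\|g-f\|)$ restores $h(\infty)=\infty$. It remains to prove that
\begin{equation}\label{bers}
|N_g(z)|\le C\gamma^n\quad\text{for }z\in V_n\setminus\ov Z.
\end{equation}

{\it Quadratic-like perturbations.} Suppose first that $v=g-f$ is analytic in $D_{20}$ and is bounded there by a small constant $\eps_1$. Cut $v$ off in the annulus $\{12\le|z|\le15\}$, which an orbit visits at most once. Straightening \cite{DH} conjugates the resulting map to a quadratic polynomial with the same multiplier, that is, to $f$. We obtain a quasiconformal map close to the identity which conjugates $f$ to $g$ on $D_4$. It agrees with $h$ on the critical orbit, hence on $\partial Z$. Its Beltrami coefficient $\mu$ is $f$-invariant on $D_4$, vanishes on the filled Julia set, and has norm at most $1/3$.

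For $0\le\sigma\le1$, let $\omega_\sigma$ solve the Beltrami equation for $\sigma\mu$, and put $g_\sigma=\omega_\sigma\circ f\circ\omega_\sigma^{-1}$. Let $W_\sigma$, fixing $\infty$, be the solution for the coefficient transported by $\Phi$, as above. The variational formula for the Schwarzian derivative gives
$$\frac{d}{d\sigma}N_{g_\sigma}(z)=-\frac6\pi\int\dot\mu\,\psi,\qquad
\psi=\frac{(1-|\zeta|^2)^2\,W_\sigma'(\zeta)^2}{(u-W_\sigma(\zeta))^4}\,du^2 .$$
The integral is taken over the $W_\sigma$-image of the exterior of $\DD$, which we identify conformally with the exterior of $\omega_\sigma(\ov Z)$. The Beltrami differential $\dot\mu$ is the transport of $\mu/(1-\sigma^2|\mu|^2)$. It is bounded by $1$, is $g_\sigma$-invariant on $\omega_\sigma(D_4)$, and vanishes on the filled Julia set.

Let $d$ be the distance from $W_\sigma(\zeta)$ to $W_\sigma(\partial\DD)$. By Koebe's theorem, $\psi$ has bounded mass, and its mass outside $D_{\Lambda d}(W_\sigma(\zeta))$ is $O(\Lambda^{-2})$. Let $z=x+iy\in V_n$ and $k\le n$. By (\ref{real}), the points outside $V_k$ are at Euclidean distance at least $\kappa\ell_k(x)\ge\kappa\gamma^{k-n}y$ from $\zeta$. Since $W_\sigma$ is uniformly quasisymmetric, a definite multiple of $\psi$ satisfies the hypothesis of Proposition \ref{key}, for an absolute $\gamma$. By invariance of $\dot\mu$,
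$$\int_\Omega\dot\mu\,\psi=\sum_{t\ge0}\int_F\dot\mu\,(g_\sigma)_*^t\psi=\lim_{s\to1}\int_F\dot\mu\,\phi=O(\gamma_1^n).$$
The mass of $\psi$ outside $\Omega$ is exponentially small as well. Integration in $\sigma$ proves (\ref{bers}) in this case.

{\it Arbitrary perturbations.} Write $g=f+\eps v$, and expand $v=\sum v_k$ as in Lemma \ref{faber}. Define $L>0$ and $\tau_0\in(0,1)$ by $L\tau_0=\log(2A)$ and $L(1-\tau_0)=\eta/6$. Put
$$g^\tau=f+\eps\sum_ke^{kL(\tau-\tau_0)}v_k,\qquad0\le\operatorname{Re}\tau\le1 .$$
Then $g^{\tau_0}=g$. For all $\tau$ we have $|g^\tau-f|\le C\eps$ on $U(\eta/2)$. For $\operatorname{Re}\tau=0$, the same bound holds on $D_{20}$.

So for small $\eps$, the function $\tau\mapsto N_{g^\tau}(z)$ is holomorphic and bounded by $6$ on the strip. By the previous case, it is $O(\gamma_1^n)$ on the line $\operatorname{Re}\tau=0$. The three lines theorem gives $|N_g(z)|\le C\gamma_1^{(1-\tau_0)n}$.
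\end{proof}

\head{Conclusion of the proof.}
We first note that, for $\theta$ of bounded type,
\begin{equation}\label{disk}
D_{C^{-n}}(c_1)\subset V_n .
\end{equation}
Indeed, let $w\notin V_n$. By symmetry, from one of its two preimages, say $z$, Brownian motion hits $Z^*$ before $\ov Z$ with probability at least $1/2$. By (B), the point $z$ lies in a fixed cone at $c$. By Theorem \ref{bounds}(III), it lies outside $V_{n+j}$. By (N) and Lemma \ref{geom}(I), its height is therefore at least $C^{-n}$. Koebe's theorem gives $|z-c|\ge\kappa C^{-2n}$, and $|w-c_1|=|z-c|^2$.

Proposition \ref{decay} and (\ref{disk}) yield
\begin{equation}\label{holder}
|\mu_h(z)|\le C|z-c_1|^{\alpha_0},\qquad\alpha_0=\alpha_0(\eta)>0 .
\end{equation}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\theta$ be any irrational number, and take $\theta_i$ as in Theorem \ref{hedge}. The exterior Riemann maps converge, so $U_{\theta_i}(\eta/2)\subset U_\theta(\eta)$ for large $i$. Apply Proposition \ref{decay}, with $\eta/2$, to the maps $f_{\theta_i}+(g-f_\theta)$. A subsequence of the conjugacies converges to a quasiconformal map $h$, which satisfies (I), the bound in (II), and (\ref{holder}). The points of the critical orbit are bounded holomorphic functions of $g$, and this gives the rest of (II).

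The circle is covered by a chain of at most $2q_{n+1}$ adjacent arcs of level $n$. By Theorem \ref{bounds}(I), $\ell_n$ has a positive lower bound depending only on $q_{n+1}$. So for each $n$, the sets $V_n$ corresponding to $\theta_i$ contain a fixed neighborhood of $H_\theta$ when $i$ is large. On this neighborhood $|\mu_h|\le C\gamma^n$, which proves (III).

Part (IV) is a standard consequence of (\ref{holder}); compare \cite{McM2}. For small $r$, write $h=h''\circ h'$, where $h'$ has Beltrami coefficient $\mu_h$ on $D_{\sqrt r}(c_1)$ and zero elsewhere. Then $h'$ has dilatation $O(r^{\alpha_0/2})$, and $h''$ is conformal on the image of this disk. Hence, for $r/2\le|z-c_1|\le r$, the function
$$\log\frac{h(z)-h(c_1)}{z-c_1}$$
has oscillation $O(r^\alpha)$ for some $\alpha>0$. Summing over dyadic $r$ shows that it has a bounded limit at $c_1$, approached at the rate $O(|z-c_1|^\alpha)$. This is (IV), and (V) follows by rescaling.
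\end{proof}

\appendix

\section{Application to the linearization and measure problems}

The Brjuno condition is known to be optimal for quadratic polynomials \cite{Yo}, and more recently for all polynomials \cite{DLZ}. Theorem \ref{main} shows that it is optimal for all nearby analytic maps, including those which have no extension beyond a thin neighborhood of the hedgehog. It also carries over to these maps the theorem of Lim \cite{Lim} that the postcritical set of $f_\theta$ has zero area.

\begin{cor}
Let $\theta$ be irrational, and let $g\in\bB_\theta(\eta,\eps)$ be as in Theorem \ref{main}. Then:
\begin{itemize}
\item[(I)] $g$ is linearizable at $0$ if and only if $\theta$ is a Brjuno number;
\item[(II)] the closure of the critical orbit of $g$ has zero area.
\end{itemize}
\end{cor}

\begin{proof}
If $\theta$ is a Brjuno number, then $g$ is linearizable by Brjuno's theorem. Conversely, suppose $g$ is linearizable. The invariant continuum $h(H_\theta)$ contains $0$, so it meets every small invariant circle. It therefore contains each of these circles. So $H_\theta$ is a neighborhood of $0$, and $f_\theta$ is linearizable. By Yoccoz's theorem \cite{Yo}, $\theta$ is a Brjuno number.

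Part (II) follows from \cite[Theorem A]{Lim}, since quasiconformal maps preserve sets of zero area.
\end{proof}

\end{document}
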